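\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\alph{enumi})}

\title{Area-minimizing cones over exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Kervaire sphere of every sufficiently large dimension $4m+1$ is the link of an area-minimizing cone in $\R^{4m+6}$. To our knowledge, no area-minimizing cone over an exotic sphere was known before.
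\end{abstract}

\maketitle

\section*{Introduction}

The cone over a closed oriented submanifold $\Sigma$ of the unit sphere is called area-minimizing if its intersection with the unit ball has least mass among all integral currents with boundary $\Sigma$. Such cones model the singularities of solutions of the Plateau problem, and $\Sigma$ is called the link of the cone.

The first singular examples of codimension one were found in 1969 by Bombieri-De Giorgi-Giusti \cite{BDG}. Many more, in various codimensions, are due to Lawson \cite{Lawson}, Ferus-Karcher \cite{FK} and Lawlor \cite{Lawlor}. Typical links are products of spheres and isoparametric hypersurfaces, so that the singularity is visible in the topology of the cone.

Minimizing cones which are topological manifolds are harder to find. By a theorem of Prill \cite{Prill}, a complex cone with this property is linear. Lawson-Osserman \cite{LO} found a singular minimal cone over a three-sphere, which Harvey-Lawson \cite{HarveyLawson} showed to be calibrated, and Xu-Yang-Zhang \cite{XYZ} gave further minimizing cones of this type. In codimension one, the links in question are the non-equatorial minimal hyperspheres of Chern's spherical Bernstein problem, see \cite{Hsiang,HS,Tomter,QWZ}. Cui recently showed that some of them span minimizing cones, answering a question of Ilmanen-White \cite{IW}; we refer to the account in \cite{Zhang}. All of these links are standard spheres.

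This leaves the question of whether the link of an area-minimizing cone can be homeomorphic but not diffeomorphic to a sphere. Our main result is that it can.

\begin{maintheorem}\label{MainTheorem}
There is $m_0$ such that, for every $m\geq m_0$, the Kervaire sphere of dimension $4m+1$ has a minimal embedding into the unit sphere $S^{4m+5}$ whose cone is area-minimizing.
\end{maintheorem}

By the work of Browder \cite{Browder} and Hill-Hopkins-Ravenel \cite{HHR}, the Kervaire sphere of dimension $4m+1$ is exotic for all $m\geq 32$.

Two earlier results are closest to Theorem \ref{MainTheorem}. Brieskorn \cite{Brieskorn} realized the Kervaire sphere as the link of the singularity of the complex hypersurface $w_1^2+\dots+w_n^2=z^3$. This hypersurface is area-minimizing, but it is not a cone, and the link of its tangent cone is singular. Hsiang-Hsiang-Sterling \cite{HHS} constructed minimal immersions of Kervaire spheres into round spheres with codimension two. Our proof of the minimizing property rests on Lawlor's criterion \cite{Lawlor}, and this requires an embedding together with bounds on its curvature and its normal radius.

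\vspace{2mm}

The construction goes as follows. We consider submanifolds of $S^{2n+3}\subset\C^n\times\C^2$ which are invariant under $S^1\times O(n)$, where the circle acts with weights $(d,2,2k)$. By the method of Hsiang-Lawson \cite{HL}, minimal ones correspond to weighted geodesics $(x,y,\rho)$ in a three-dimensional space. The geodesic equation depends on
\[
\eps=(2n)^{-1/2},\qquad \kappa=1/k,\qquad a=d/k,
\]
and we treat these as real parameters. For $\eps=\kappa=0$ the weight is $\sqrt{y^2+a^2\rho^2}$ times an anisotropic Gaussian. Gaussian limits are also used by Zhang \cite{Zhang}, who combines them with Lawlor's criterion to obtain minimizing hypercones from closed profiles. Our profiles are not closed and have to be followed all the way to the singular orbits.

The key observation is that, for $a^2=2$, every line parallel to the $x$-axis through the ellipse $y^2+2\rho^2=1$ solves the limit system. Normal to the ellipse, the linearization along such a line is Hermite's equation $u''-xu'+\nu u=0$, and $\nu$ runs from $2$ to $4$ along the ellipse. At $\nu=3$ it has the odd solution $x^3-3x$, which allows a nearby solution to collapse at one end and to open up at the other. The same mode governs the degenerate neckpinches of Angenent-Vel\'azquez \cite{AV}. We detect these solutions by a winding number that is computed from the linearization. Winding numbers around an explicit solution were used to construct Einstein metrics by Nienhaus-Wink \cite{NW}.

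An integral identity shows that $a^2>2$ for all solutions obtained in this way, whereas $a^2\to2$ as they approach the line. Hence $a$ sweeps out an interval. This interval persists for small $\kappa$ and $\eps$, and it contains a fraction $d/k$ with $d\equiv 3$ mod $8$. We fix $k$ and $d$ and let $n\to\infty$. The curvature of the resulting Kervaire spheres grows like $\sqrt n$, while Lawlor's criterion tolerates linear growth.

\vspace{2mm}

\textit{Structure.} Section \ref{SecPrelim} contains the version of Lawlor's criterion that we need and the reduction to an ODE. In section \ref{SecCoord} we rescale the ODE and set up a shooting problem. The limit system is analyzed in section \ref{SecLimit}, and the shooting problem is solved in section \ref{SecDegree}. In section \ref{SecProof} we prove Theorem \ref{MainTheorem} and comment on its scope.

\section{Preliminaries}\label{SecPrelim}

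\subsection{Lawlor's criterion}

For a submanifold $\Sigma$ of the unit sphere, normal vectors are understood to be tangent to the sphere, and $A_v$ denotes the shape operator. Norms of tensors are Hilbert-Schmidt norms. The next lemma is a crude case of the criterion in \cite{Lawlor}. We include the short proof.

\begin{lemma}\label{LawlorLemma}
Let $N\geq8$ and let $\Sigma^{N-1}$ be a closed, oriented, embedded minimal submanifold of a unit sphere. Suppose that
\[
|A_v|\leq \frac N8\qquad\text{and}\qquad |\langle v,p'\rangle|\leq\frac N8|p-p'|^2
\]
for all $p,p'\in\Sigma$ and all unit normal vectors $v$ at $p$. Then the cone over $\Sigma$ is area-minimizing.
\end{lemma}

\begin{proof}
Consider the map $(r,p,v)\mapsto r(p+v)$, where $r>0$ and $v$ is normal at $p$ with $|v|\leq\sqrt8/N$. It is a local diffeomorphism since $|A_v|<\frac12$. If $r(p+v)=r'(p'+v')$ with $p\neq p'$, then
\[
r=r'\left(1-\tfrac12|p-p'|^2+\langle v',p\rangle\right)<r',
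\]
and likewise $r'<r$. So the map is injective.

Put $s=N^2|v|^2/8\in[0,1]$. Define $\beta=\frac1Nr^N(1-s)\,p^*\vol_\Sigma$ on the image, and $\beta=0$ elsewhere. This form is Lipschitz. The form $p^*\vol_\Sigma$ is simple, has norm $r^{1-N}/\det(I-A_v)$, and its kernel is spanned by $p$ and the normal space at $p$. On this kernel, $r$ and $rv$ are Euclidean coordinates. Thus $d\beta$ is simple and
\[
|d\beta|^2=\frac{(1-s+2s/N)^2+s/2}{\det(I-A_v)^2}.
\]
The numerator is at most $1-s+2s/N+s/2\leq1-s/4$. Since $A_v$ is traceless and $\log(1-\lambda)\geq-\lambda-\lambda^2$ for $|\lambda|\leq\frac12$, the denominator is at least $1-2|A_v|^2\geq1-s/4$. Hence $d\beta$ has comass at most one, and it restricts to the volume form of the cone. Applying Stokes' theorem to mollifications of $\beta$ proves the claim.
\end{proof}

\subsection{Invariant submanifolds and Kervaire spheres}\label{SubsecAction}

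Let $n\geq3$, let $d$ be odd and let $k$ be coprime to $d$. The group $G=S^1\times O(n)$ acts on $S^{2n+3}\subset\C^n\times\C^2$ by
\[
(e^{i\theta},B)(w,z_1,z_2)=(e^{id\theta}Bw,\ e^{2i\theta}z_1,\ e^{2ik\theta}z_2).
\]
We write $w\cdot w$ for the complex bilinear square. Note that $|w|$ and $w\cdot w$ determine the $O(n)$-orbit of $w$. We work in the slice
\[
\mathcal S=\{(w_1e_1+iw_2e_2,z_1,z_2)\in S^{2n+3}\ |\ w_1,w_2>0,\ z_1,z_2\in\R\}.
\]
Call a point of $\mathcal S$ \emph{regular} if $z_1\neq0$, or if $z_2\neq0$ and $w_1\neq w_2$. All regular points have the isotropy group
\[
H=\{(\pm1,\diag(\pm I_2,B'))\ |\ B'\in O(n-2)\}.
\]

Rotations in the $(e_1,e_j)$- and $(e_2,e_j)$-planes, $j\geq3$, give $2(n-2)$ orthogonal tangent vectors of the orbit, of lengths $w_1$ and $w_2$. They are orthogonal to the two vectors given by the rotation in the $(e_1,e_2)$-plane and by the circle. Computing the Gram determinant of these two, we see that the volume of the orbit through a regular point is a constant multiple of
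\begin{equation}\label{Volume}
\mathcal V=(w_1w_2)^{n-2}\sqrt{|w|^2(z_1^2+k^2z_2^2)+\tfrac14d^2(w_1^2-w_2^2)^2}.
\end{equation}

\begin{lemma}\label{Reduction}
Let $\gamma$ be a geodesic of $\mathcal V^2g_{\mathcal S}$ consisting of regular points, where $g_{\mathcal S}$ is the round metric. Then $G\cdot\gamma$ is a minimally immersed submanifold of dimension $2n-1$.
\end{lemma}

\begin{proof}
This is the reduction of \cite{HL}. The slice is orthogonal to the orbits. It is open in the fixed point set of $O(n-2)$ and the involution $(w,z)\mapsto(\diag(1,-1,1,\dots,1)\bar w,\bar z)$, which normalizes $G$. Hence the mean curvature vector along $\gamma$ is tangent to $\mathcal S$. It vanishes because the volume $\int_\gamma\mathcal V$ is stationary under variations within $\mathcal S$.
\end{proof}

The Brieskorn manifold
\[
W^{2n-1}(d)=\{(w,z_1)\in S^{2n+1}\ |\ w\cdot w=z_1^d\}
\]
is $G$-invariant and has cohomogeneity one. For odd $n$ and $d\equiv\pm3$ mod $8$ it is the Kervaire sphere, see \cite{Brieskorn}. The curve $w_1^2-w_2^2=z_1^d$, $z_1\geq0$, is orthogonal to the orbits. It runs through regular points from
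\[
p_0=\left(\tfrac1{\sqrt2}(e_1+ie_2),0,0\right)
\]
to a point with $w_2=0$ and $w_1,z_1\neq0$. All points of the latter kind in the closure of $\mathcal S$ have the same isotropy group. A closed cohomogeneity one manifold with two singular orbits is determined by the isotropy groups along a normal geodesic joining them, cf.\ \cite[Chapter IV.8]{Bredon}. Therefore a smooth closed submanifold $G\cdot\gamma$ is diffeomorphic to $W^{2n-1}(d)$ if $\gamma$ meets each of its orbits once and runs through regular points from $p_0$ to a point with $w_2=0$ and $w_1,z_1\neq0$.

\section{Rescaled coordinates}\label{SecCoord}

\subsection{$(x,y,\rho)$-coordinates}

Set $\eps=(2n)^{-1/2}$, $\kappa=1/k$, $a=d/k$ and
\[
\Pi(w,z_1,z_2)=\frac1\eps\left(\frac{z_1}{|w|},\ \frac{z_2}{|w|},\ \frac{w\cdot w}{2|w|^2}\right).
\]
On $\mathcal S$, the map $\Pi$ provides coordinates $X=(x,y,\rho)$ with range $\{4\eps^2\rho^2<1\}$. We abbreviate $U=(x,y)$ and $Y=(y,\rho)$. We have $|w|^{-2}=1+\eps^2|U|^2$, $2w_1w_2=|w|^2\sqrt{1-4\eps^2\rho^2}$ and $g_{\mathcal S}=\eps^2|w|^2g$, where
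\[
g=|dU|^2-\frac{\eps^2(U\cdot dU)^2}{1+\eps^2|U|^2}+\frac{d\rho^2}{1-4\eps^2\rho^2}.
\]
By \eqref{Volume}, $\mathcal V^2g_{\mathcal S}$ is a constant multiple of $K^2e^{-2f}g$, where
\begin{gather*}
K=\sqrt{\kappa^2x^2+y^2+a^2\rho^2},\qquad f=f_1+f_2,\\
f_1=\frac{1-\eps^2}{2\eps^2}\log(1+\eps^2|U|^2),\qquad f_2=-\frac{1-4\eps^2}{4\eps^2}\log(1-4\eps^2\rho^2).
\end{gather*}
Let $s$ be the arclength and $T$ the unit tangent of a curve with respect to $g$. The geodesic equation becomes
\begin{equation}\label{ODE}
\nabla_TT=-V^\perp,\qquad V=\nabla(f-\log K).
\end{equation}

From now on $\eps\in[0,\frac1{10}]$, $\kappa\in[0,1]$ and $a>0$ are real parameters with
\[
b:=|a^2-2|\leq\tfrac1{100}.
\]
All coefficients extend smoothly to $\eps=0$, where $g$ is Euclidean and $f=\frac12|U|^2+\rho^2$. Sublevel sets of $f$ are compact. Note that $g$ is the product of a plane of curvature $-\eps^2$ and an interval with arclength coordinate $t$, where $2\eps\rho=\sin(2\eps t)$.

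\subsection{Caps}

In the parameter $\sigma$ with $d\sigma=ds/K$, equation \eqref{ODE} reads
\begin{equation}\label{ConformalODE}
\nabla_\sigma X_\sigma=\tfrac12\nabla K^2-|X_\sigma|^2\nabla f+\langle\nabla f,X_\sigma\rangle X_\sigma .
\end{equation}
This equation is regular at $K=0$ and has the first integral $|X_\sigma|^2-K^2$. Solutions on which the first integral vanishes solve \eqref{ODE} where $K>0$. One of them is $\bar X=(\bar x,0,0)$, where
\[
\bar x_\sigma=\kappa\bar x\sqrt{1+\eps^2\bar x^2},\qquad \bar x(0)=\xi.
\]
It is constant for $\kappa=0$ and emanates from the origin for $\kappa>0$.

\begin{lemma}\label{Caps}
There is a continuous function $r(\xi)\in(0,\frac1{10\xi}]$ on $[1,\infty)$ with the following property. For $\varphi\in[0,\frac\pi2]$ and $\kappa\leq r(\xi)$ there is a solution $X(\sigma)$, $\sigma\leq0$, of \eqref{ConformalODE} with $|X_\sigma|=K$ and $Y(0)=r(\xi)(\cos\varphi,\sin\varphi)$, which depends continuously on $(\xi,\varphi,a,\kappa,\eps)$. Moreover:
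\begin{enumerate}
\item $X-\bar X$ and its first two derivatives are $O(e^{\sigma/2})$, locally uniformly in the parameters.
\item Each of $y,\rho$ either vanishes identically or is positive with positive derivative.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $x=\bar x+\tilde x$ and $\zeta=(\tilde x,Y,\tilde x_\sigma,Y_\sigma)$. Since $0\leq\bar x\leq\xi$ and $\bar x_\sigma=O(\kappa)$, equation \eqref{ConformalODE} takes the form
\[
\tilde x_{\sigma\sigma}=N_0,\qquad y_{\sigma\sigma}=y+N_1,\qquad\rho_{\sigma\sigma}=a^2\rho+N_2,
\]
where $N(\sigma,0)=0$ and $|D_\zeta N|\leq C(\xi)(\kappa+|\zeta|)$ for small $\zeta$. The exponents $0,\pm1,\pm a$ of the linear part differ from $\frac12$, and exactly $1$ and $a$ exceed it. Thus the inhomogeneous linear problem with prescribed $Y(0)$ has a unique and bounded solution operator for the norm $\sup_{\sigma\leq0}e^{-\sigma/2}|\zeta|$. If $r(\xi)$ is small, the contraction principle gives a unique small solution, and (a) follows. Continuous dependence follows from uniqueness and the Arzel\`a-Ascoli theorem. The first integral vanishes because it does so on $\bar X$.

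The equation is symmetric under $y\mapsto-y$, so we may assume that $|N_1|\leq\frac14(|y|+|y_\sigma|)$. Then $(yy_\sigma)_\sigma\geq\frac12(y^2+y_\sigma^2)$. Since $yy_\sigma\to0$ at $-\infty$ and $y(0)\geq0$, this proves (b) for $y$. The argument for $\rho$ is the same.
\end{proof}

Fix a smooth positive function $\chi$ which is constant on $[0,\frac18]$ and satisfies $\chi(K)=K$ for $K\geq\frac14$. We continue the solution of Lemma \ref{Caps} by \eqref{ODE} until $K=\frac12$. From then on we use the \emph{modified equation}, in which $V=\nabla(f-\log\chi(K))$. The resulting curve is called the \emph{cap} with parameters $(\xi,\varphi,a,\kappa,\eps)$. The caps that we select in the end do not return to $\{K<\frac14\}$, so the modification does not affect them.

\subsection{Trapped solutions}

Let $\alpha\in[0,\pi]$ denote the angle between $T$ and $V$.

\begin{lemma}\label{AngleLemma}
There is a constant $C_0$, independent of the parameters, such that for the modified equation
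\[
|V-\nabla f|\leq C_0,\qquad|\nabla f|\geq C_0^{-1}\min\{\sqrt f,1/\eps\},
\]
and, wherever $|V|\geq1$ and $0<\alpha<\pi$,
\begin{equation}\label{AngleODE}
\bigl|\alpha_s-|V|\sin\alpha\bigr|\leq C_0\left(|V|^{-1}+\eps\right).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla x|^2=1+\eps^2x^2$ and $|\Hess x|\leq2\eps^2|x|$, and the same holds for $y$. Furthermore $|\nabla\rho|\leq1$ and $|\Hess\rho|=4\eps^2|\rho|$. It follows that the gradient and the Hessian of $\log\chi(K)$ are uniformly bounded.

If $l$ denotes the distance from the origin in the $U$-plane, then $f_1=\frac{1-\eps^2}{\eps^2}\log\cosh(\eps l)$. Hence $|\nabla f_1|=\frac{1-\eps^2}{\eps}\tanh(\eps l)$ and $|\Hess f_1|\leq2$. Similarly,
\begin{equation}\label{f2}
\partial_tf_2=\frac{1-4\eps^2}{\eps}\tan(2\eps t),\qquad 0\leq\partial_t^2f_2\leq2+3\eps^2(\partial_tf_2)^2 .
\end{equation}
Together with $\log\cosh u\leq\frac12u^2$ and $-\log\cos u\leq\frac12\tan^2u$, this gives the first two claims.

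It also shows that $\nabla_TV=O(1)+O(\eps^2|V|^2)\partial_t$. The $U$-component $V_U$ of $V$ is $O(1/\eps)$, and the part of $\partial_t$ orthogonal to $V$ has length $|V_U|/|V|$. Therefore $\nabla_T(V/|V|)=O(|V|^{-1}+\eps)$. Now differentiate $\cos\alpha=\langle T,V/|V|\rangle$ to obtain \eqref{AngleODE}.
\end{proof}

We fix a large absolute constant $R\geq4$. It is subject to finitely many conditions in this section and the next, none of which involves the parameters. Assume $\eps\leq1/R$. Then $f\geq R^2/4$ on $\{x=-R\}$, and Lemma \ref{AngleLemma} shows that on $\{f\geq R^2/4\}$
\begin{equation}\label{Block}
\alpha=\tfrac\pi4\ \Longrightarrow\ \alpha_s>0,\qquad\qquad\alpha\leq\tfrac\pi4\ \Longrightarrow\ 1\leq\tfrac12|V|\leq f_s\leq2|V|.
\end{equation}

\begin{definition}\label{Trapped}
Suppose that a cap first meets $\{x=-R\}$ at time $s_0$, transversally and with $\alpha<\frac\pi4$. For $\ell\in[0,\infty)$, let $s_\ell$ be the first time $s\geq s_0$ at which $\alpha=\frac\pi4$ or $f\geq\ell$. The cap is \emph{$\ell$-trapped} if $\alpha(s_\ell)=0$. It is \emph{$\infty$-trapped} if $\alpha\leq\frac\pi4$ on its entire remaining interval of existence $[s_0,s_\infty)$.
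\end{definition}

By \eqref{Block}, the time $s_\ell$ is finite for finite $\ell$ and depends continuously on $\ell$ and the parameters. Along an $\infty$-trapped cap we have $f\to\infty$ and $\int|V|\,ds=\infty$.

\begin{lemma}\label{TrappedAngle}
Let a cap be $\ell$-trapped for some $\ell\in[0,\infty]$. For $s\in[s_0,s_\ell)$, let $\mu$ be the infimum of $|V|$ on $[s,s_\ell)$. Then $\sin\alpha(s)\leq2C_0(\mu^{-1}+\eps)\mu^{-1}$.
\end{lemma}

\begin{proof}
Otherwise \eqref{AngleODE} gives $\alpha_s\geq\frac12|V|\sin\alpha>0$ on all of $[s,s_\ell)$. For finite $\ell$ this contradicts $\alpha(s_\ell)=0$. For $\ell=\infty$ it forces $\alpha$ to exceed $\frac\pi4$.
\end{proof}

\section{Estimates for the limit system}\label{SecLimit}

Throughout this section $\kappa=\eps=0$. We measure $s$ from the tip $(\xi,0,0)$ of the cap. With $\omega=Ke^{-f}$, equation \eqref{ODE} reads
\begin{equation}\label{SturmForm}
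\begin{gathered}
(\omega x_s)_s=-\omega x,\qquad(\omega y_s)_s=\omega(K^{-2}-1)y,\\
(\omega\rho_s)_s=\omega(a^2K^{-2}-2)\rho .
\end{gathered}
\end{equation}
Where the curve is a graph $Y(x)$, we denote derivatives with respect to $x$ by a prime. With $\Phi(Y)=\log\chi(K)-\frac12y^2-\rho^2$ we have $V=(x,-\nabla\Phi)$, and the modified equation becomes
\begin{equation}\label{GraphODE}
Y''=(1+|Y'|^2)Z,\qquad Z=xY'+\nabla\Phi(Y).
\end{equation}
Here $(0,Z)$ is the projection of $-V$ along $T$ to the $Y$-plane. In particular,
\begin{equation}\label{ZvsAlpha}
|Z|\leq|V|\sin\alpha/|x_s| .
\end{equation}
The Hessian of $\Phi$ is bounded, and for $K\geq\frac14$ we have
\begin{equation}\label{GradPhi}
\nabla\Phi=(K^{-1}-K)\nabla K+(a^2-2)(0,\rho),\qquad1\leq|\nabla K|\leq a .
\end{equation}
Thus, if $a^2=2$, every point of the ellipse $E=\{y^2+2\rho^2=1\}$ is a constant solution of \eqref{GraphODE}.

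\begin{lemma}\label{ConeLemma}
Let $Y$ solve \eqref{GraphODE} on an interval contained in $\{|x|\geq R\}$, and put $h=|Z|^2-\frac14|\nabla\Phi|^2$.
\begin{enumerate}
\item Wherever $h\geq0$, we have $xh'\geq x^2h$. In particular, if $h\leq0$ at some point, then $h\leq0$ at all points with smaller $|x|$.
\item Wherever $h\leq0$, $K\geq\frac12$ and $|1-K^{-2}|>10b$, we have
\[
x\left(\log|K^2-1|\right)'\geq\tfrac23.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $Z'=x(1+|Y'|^2)Z+(I+\Hess\Phi)Y'$. If $h\geq0$, then $|\nabla\Phi|\leq2|Z|$ and $|xY'|\leq3|Z|$. Hence $xh'\geq(2x^2-C)|Z|^2\geq x^2h$, as $R$ is large.

In (b), the second term in \eqref{GradPhi} has norm at most $bK$, which is at most a tenth of the norm of the first term. Since $xK'=\langle\nabla K,Z-\nabla\Phi\rangle$ and $|Z|\leq\frac12|\nabla\Phi|$, we get $xK'/(K-K^{-1})\geq1-0.1-0.55>\frac13$.
\end{proof}

\begin{lemma}\label{RightSide}
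If $\xi$ is large, then the cap is a graph over $[R,\xi)$. Along the cap, $K$ increases to $\frac12$, and it reaches this value at some $x_1\geq\xi/2$. On $[R,x_1]$ we have $h\leq0$, $K\geq\frac12$ and $1-K^{-2}\leq10b$. At $x=R$,
\[
|K-1|+|Y'|\leq C(b+\xi^{-2/3}).
\]
\end{lemma}

\begin{proof}
By \eqref{SturmForm}, $x_s<0$ as long as $x>0$. Put $P=KK_s$. As long as also $K\leq\frac12$,
\[
\frac{(\omega P)_s}{\omega}=y_s^2+a^2\rho_s^2+\frac{y^2+a^4\rho^2}{K^2}-y^2-2a^2\rho^2\geq K_s^2+\frac12 .
\]
So $P>0$. Since $\omega_s/\omega\leq K_s/K+\xi+1$, it follows that $P_s+(\xi+1)P\geq\frac12$ and hence $K^2\geq(s-1)/(\xi+1)$. Therefore $K$ reaches $\frac12$ at a time $s_1\leq(\xi+5)/4$, and $x_1\geq\xi/2$.

On $[s_1-\frac18,s_1]$ we have $\frac14\leq K\leq\frac12$, $\xi/2\leq|V|\leq2\xi$ and $\pi-\alpha\leq\frac\pi2+C/\xi$. By \eqref{AngleODE}, $\pi-\alpha\leq C\xi^{-2}$ at $s_1$. So \eqref{ZvsAlpha} gives $|Z|\leq C/\xi$ at $x_1$, whereas $|\nabla\Phi|\geq1$. Lemma \ref{ConeLemma}(a) now shows that $h\leq0$ for $R\leq x\leq x_1$. In particular $|xY'|\leq\frac32|\nabla\Phi|$, and the graph extends to $x=R$.

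By Lemma \ref{ConeLemma}(b), $K$ cannot drop below $\frac12$ as $x$ decreases. If $1-K^{-2}>10b$ held at some point, then $K$ would increase from there up to $x_1$, which is absurd. If $K^{-2}-1>10b$ at $x=R$, then this persists up to $x_1$, and $1-K(R)^2\leq(R/x_1)^{2/3}$. Together with \eqref{GradPhi}, this gives the last claim.
\end{proof}

\begin{lemma}\label{Nodal}
Let $u$ be $y$ or $\rho$. Let $I$ be a component of $\{u\neq0\}$ on which \eqref{SturmForm} holds. If $I$ is unbounded, assume that its end is a graph for which $Y$ and $Y'$ grow polynomially. Then $I$ meets $\{|x|<4\}$.
\end{lemma}

\begin{proof}
We argue as in Ecker \cite{Ecker}. Multiplying the equation for $x$ by $xu^2$ and using $|x_s|\leq1$ gives
\[
\int_Ix^2u^2\omega\leq\int_I\left(u^2+2|xuu_s|\right)\omega,
\]
and hence $\int_Ix^2u^2\omega\leq\int_I(2u^2+4u_s^2)\omega$. The equation for $u$ gives $\int_Iu_s^2\omega\leq2\int_Iu^2\omega$. So $x^2\leq10$ somewhere on $I$.
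\end{proof}

We recall some facts on Hermite's equation $u''-xu'+\nu u=0$, see \cite[Chapter 16]{WW}. Its solutions of polynomial growth at $+\infty$ are the multiples of $u_\nu=e^{x^2/4}D_\nu$, where $D_\nu$ is the parabolic cylinder function. We have $u_\nu\sim x^\nu$ at $+\infty$, $u_\nu'=\nu u_{\nu-1}$ and $u_3=x^3-3x$. If $\nu$ is not an integer, then
\[
u_\nu(x)\sim\frac{\sqrt{2\pi}}{\Gamma(-\nu)}\,|x|^{-\nu-1}e^{x^2/2}\qquad\text{as }x\to-\infty,
\]
locally uniformly in $\nu$. As $R$ is large, it follows that
\begin{equation}\label{HermiteSign}
(\nu-3)\,u_\nu''(x)>0\qquad\text{for }x\leq-R\text{ and }\tfrac12\leq|\nu-3|\leq\tfrac34 .
\end{equation}

For a cap which is a graph over $[-R,\xi)$, we set
\[
\nu=2+4\rho^2|_{x=0},\qquad e=\frac{\nabla K}{|\nabla K|}\Big|_{x=0},
\]
and we let $\tau$ be the rotation of $e$ by $\frac\pi2$ in the $(y,\rho)$-plane. We write $Z_e$ and $Z_\tau$ for the components of $Z(-R)$ in this frame. Note that $\nu=2$ if $\varphi=0$.

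\begin{proposition}\label{Linearization}
There are $\delta>0$ and $\xi_1\geq\delta^{-3/2}$ such that the following holds for $b\leq\delta$ and $\xi\geq\xi_1$. The cap is a graph over $[-R,\xi)$ with $\alpha<\frac\pi4$ at $x=-R$, and on $[-R,R]$ it stays within distance $\frac1{200}$ of a point of $E$. In particular, $\nu>\frac{15}4$ if $\varphi=\frac\pi2$. If $|\nu-3|\leq\frac34$, then $y,\rho>0$ for $x\geq-R$, and:
\begin{enumerate}
\item If $b\geq\xi^{-2/3}$, then $(a^2-2)Z_\tau>0$, and the cap is not $\ell$-trapped for any $\ell\in[0,\infty]$.
\item If $|\nu-3|\geq\frac12$, then $Z_\tau=0$ implies $(3-\nu)Z_e>0$, and the cap is not $\ell$-trapped for any $\ell\in[0,\infty]$.
\item If the cap is $\infty$-trapped, then $1-K^{-2}>10b$ at $x=-R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\bar Y$ be the point of $E$ closest to $Y(0)$, where $Y$ is regarded as a function of $x$. Put
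\[
\lambda=|Y(0)-\bar Y|+|Y'(0)|+b .
\]
By Lemma \ref{RightSide} and smooth dependence on the data, these quantities are defined for small $b$ and large $\xi$, and
\begin{equation}\label{LambdaBound}
0<\lambda\leq C(b+\xi^{-2/3}).
\end{equation}
This gives the first claims. If $|\nu-3|\leq\frac34$, then $y$ and $\rho$ do not vanish on $[-R,R]$. By Lemma \ref{Nodal}, they are positive for all $x\geq-R$.

\vspace{2mm}

\textit{Step 1.} An $\ell$-trapped cap is a graph up to time $s_\ell$, and for $x\leq-R$ it satisfies
\begin{equation}\label{LeftCone}
|Z|\leq C/|x|,\qquad h\leq0,
\end{equation}
with $C$ independent of $R$.

\vspace{2mm}

Indeed, $|V|$ is comparable to the increasing function $\sqrt f$. So Lemma \ref{TrappedAngle} gives $\alpha\leq C|V|^{-2}$. Thus $x_s=x/|V|+O(|V|^{-2})\leq x/(2|V|)<0$, and \eqref{ZvsAlpha} gives the bound on $Z$. If $\ell$ is finite, then $Z=0$ at time $s_\ell$, and Lemma \ref{ConeLemma}(a) yields $h\leq0$. If $\ell=\infty$, then $|xY'|\leq C(1+|Y|)$ shows that the graph extends to $x=-\infty$ with polynomial growth. By Lemma \ref{ConeLemma}(a), a positive value of $h$ would grow like $e^{x^2/2}$, which contradicts the bound on $Z$.

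\vspace{2mm}

\textit{Step 2.} Passage to the linearization.

\vspace{2mm}

Suppose that one of (a)-(c) fails along a sequence with $b\to0$, $\xi\to\infty$ and $|\nu-3|\leq\frac34$. After passing to a subsequence, $\bar Y$ converges to a point of $E$ in the open positive quadrant, $(a^2-2)/\lambda\to\gamma$, and
\[
(Y-\bar Y)/\lambda\to u\,e+v\,\tau\qquad\text{in }C^2_{\rm loc}(\R).
\]
Here and below, $e$, $\tau$ and $\nu$ denote the limits. We have $v(0)=0$ and $(u,v,\gamma)\neq0$. By \eqref{GraphODE}, $Z/\lambda\to u''e+v''\tau$.

For $a^2=2$ we have $\Phi=\log K-\frac12K^2$ near $E$, so on $E$
\[
\Hess\Phi=-2\nabla K\otimes\nabla K=-\nu\,e\otimes e .
\]
Moreover, $\partial\Phi/\partial(a^2)=\rho^2/(2K^2)$. Denote the components of the gradient of this function by $c_e$ and $c_\tau$. Then $c_\tau>0$, since $\rho$ increases along $E$ in the direction $\tau$. The limit solves
\[
u''-xu'+\nu u=\gamma c_e,\qquad v''-xv'=\gamma c_\tau .
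\]
Where $h\leq0$, we have $|xY'|\leq C(|Y-\bar Y|+b)$. Hence, by Lemma \ref{RightSide}, $u$, $v$ and their derivatives grow polynomially at $+\infty$. In particular,
\[
v'=-\gamma c_\tau e^{x^2/2}\int_x^\infty e^{-s^2/2}\,ds .
\]

If $\gamma\neq0$, then $\gamma v''>0$ for $x\leq0$, and $v$ does not grow polynomially at $-\infty$. If $\gamma=0$, then $v=0$ and $u$ is a nonzero multiple of $u_\nu$. In this case the inequality $1-K^{-2}\leq10b$ of Lemma \ref{RightSide} gives $u\leq0$ for $x\geq R$. Thus
\begin{equation}\label{RadialLimit}
\gamma=0\quad\Longrightarrow\quad u=-c\,u_\nu\ \text{ with }c>0 .
\end{equation}

Suppose that the caps of the sequence are trapped, with possibly varying $\ell$. By Step 1, either $u''$ and $v''$ have a common zero in $(-\infty,-R]$, or $u$ and $v$ grow polynomially at $-\infty$. The second case occurs if the caps are $\infty$-trapped. In both cases $\gamma=0$, and \eqref{HermiteSign} and \eqref{RadialLimit} give $|\nu-3|<\frac12$. In the second case $\nu=3$.

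\vspace{2mm}

\textit{Step 3.} Conclusion.

\vspace{2mm}

In the situation of (a), estimate \eqref{LambdaBound} gives $\gamma\neq0$. So eventually the caps are not trapped, and $Z_\tau$ has the sign of $\gamma$. In the situation of (b), the caps are eventually not trapped by Step 2. If $Z_\tau=0$ along the sequence, then $\gamma=0$, and \eqref{HermiteSign} and \eqref{RadialLimit} give the sign of $Z_e$. In the situation of (c), we have $b/\lambda\to0$, while $(K-1)/\lambda$ at $x=-R$ tends to a positive multiple of $-u_3(-R)>0$. In each case we obtain a contradiction.
\end{proof}

\begin{proposition}\label{LimitTrapped}
Let a cap with $b\leq\delta$, $\xi\geq\xi_1$ and $|\nu-3|\leq\frac12$ be $\infty$-trapped. Then it is a graph over $(-\infty,\xi)$ with $y,\rho>0$, and $K\geq\frac12$ for $x\leq x_1$. As $x\to-\infty$, eventually $\rho_s>0$, and $|U|/\rho\to0$. Furthermore, $a^2>2$.
\end{proposition}

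\begin{proof}
By Proposition \ref{Linearization}(c), \eqref{LeftCone} and Lemma \ref{ConeLemma}(b), $K$ increases to infinity as $x$ decreases from $-R$. So the cap solves the unmodified equation, and $y,\rho>0$ by Lemma \ref{Nodal}. For $x\leq-R$, estimate \eqref{LeftCone} gives
\[
x\rho'=(2-a^2K^{-2})\rho+O(1/|x|),\qquad xy'=(1-K^{-2})y+O(1/|x|).
\]
Here $a^2K^{-2}\leq(2+b)(1-10b)\leq2$. Since $\rho(-R)\geq\frac13$ and $R$ is large, we get $\rho\geq\frac13-C/R\geq\frac16$. Therefore $x\rho'\geq\frac32\rho$ eventually, whereas $y=O(|x|)$. This proves the asymptotic statements.

Since $\rho$ is a positive solution of the last equation in \eqref{SturmForm}, every compactly supported function $u$ satisfies
\[
\int\left(u_s^2+(a^2K^{-2}-2)u^2\right)\omega=\int\rho^2\left((u/\rho)_s\right)^2\omega\geq0 .
\]
We have $y,\omega=O(s)$ at the tip, $y\leq K$, and $\omega$ has Gaussian decay at infinity. So by cutting off we see that the left hand side is also nonnegative for $u=y$. On the other hand, $\int(y_s^2+(K^{-2}-1)y^2)\omega=0$ by \eqref{SturmForm}. Subtracting $a^2$ times this identity yields
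\[
(a^2-2)\int y^2\omega\geq(a^2-1)\int y_s^2\,\omega>0 .\qedhere
\]
\end{proof}

\section{A winding number argument}\label{SecDegree}

In this section $\nu=\nu(\xi,\varphi,a)$ always refers to the cap with $\kappa=\eps=0$. Consider the $\infty$-trapped caps of the limit system with $\xi=\xi_1$, $b\leq\delta$ and $|\nu-3|\leq\frac12$. Their parameters form a compact set. By Proposition \ref{LimitTrapped}, there is $\eta\in(0,\delta/2)$ such that $a^2>2+2\eta$ for all of them. Choose $\xi_2>\xi_1$ with $\xi_2^{-2/3}\leq\eta$, and put
\[
\Omega=\left\{(\xi,\varphi,a)\ \middle|\ \xi_1<\xi<\xi_2,\ 0<\varphi<\tfrac\pi2,\ b<\delta,\ |\nu-3|<\tfrac12\right\}.
\]
At a boundary point of $\Omega$ we have $\xi\in\{\xi_1,\xi_2\}$, or $b=\delta$, or $|\nu-3|=\frac12$. We call the points of the last two kinds \emph{lateral}.

Let $\mathcal Z\subset\overline\Omega$ be the compact set of parameters for which the cap of the limit system is $\infty$-trapped. By Proposition \ref{Linearization}(a),(b) and the choice of $\eta$, it contains no lateral points, and
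\begin{equation}\label{Faces}
a^2>2+2\eta\ \text{ on }\mathcal Z\cap\{\xi=\xi_1\},\qquad a^2<2+\eta\ \text{ on }\mathcal Z\cap\{\xi=\xi_2\}.
\end{equation}

\begin{proposition}\label{Existence}
For every neighborhood $\mathcal N$ of $\mathcal Z$ in $\overline\Omega$ there is $\eps_0>0$ with the following property. If $\kappa,\eps\in[0,\eps_0]$ and $a_0^2\in[2+\eta,2+2\eta]$, then there is $(\xi,\varphi,a_0)\in\mathcal N$ such that the cap with parameters $(\xi,\varphi,a_0,\kappa,\eps)$ is $\infty$-trapped.
\end{proposition}

\begin{proof}
We may assume that $\mathcal N$ is compact, contains no lateral points, and satisfies \eqref{Faces} in place of $\mathcal Z$. For small $\kappa$ and $\eps$, Definition \ref{Trapped} applies to all caps with $(\xi,\varphi,a)\in\overline\Omega$. For finite $\ell$, take the vector $-V^\perp$ at time $s_\ell$, transport it back to $s_0$ with the normal connection of the cap, and project it along $T$ to the $Y$-plane. This defines a map
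\[
F_\ell^{\kappa,\eps}\colon\overline\Omega\to\R^2,
\]
which is continuous in all variables and vanishes exactly at the $\ell$-trapped caps. Note that $F_0^{0,0}=Z(-R)$. Fix $\xi_*\in(\xi_1,\xi_2)$.

\vspace{2mm}

\textit{Step 1.} The map $(F_0^{0,0},\xi-\xi_*)$ has degree $\pm1$ on $\Omega$.

\vspace{2mm}

Let $\psi=\psi(\nu)\in[0,1]$ be continuous, equal to $1$ for $|\nu-3|\leq\frac12$ and equal to $0$ for $|\nu-3|\geq\frac34$. On the rectangle $\{\xi=\xi_*,\ 0\leq\varphi\leq\frac\pi2,\ b\leq\delta\}$ consider
\[
J=(J_1,J_2)=\bigl(\psi Z_e+(1-\psi)(3-\nu),\ \psi Z_\tau\bigr).
\]
By Proposition \ref{Linearization}(a),(b), all zeros of $J$ lie in $\Omega$. Moreover, $J_1>0$ for $\varphi=0$, $J_1<0$ for $\varphi=\frac\pi2$, and $(a^2-2)J_2\geq0$ for $b=\delta$. So the linear homotopy from $J$ to $(\frac\pi4-\varphi,a^2-2)$ has no zeros on the boundary of the rectangle, and $J$ has winding number $\pm1$ there. On $\Omega$, the map $J$ is $F_0^{0,0}$ written in the frame $(e,\tau)$. This frame is defined on the whole rectangle, so it does not affect the degree.

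\vspace{2mm}

\textit{Step 2.} Homotopy.

\vspace{2mm}

A limit of $\ell$-trapped caps with $\ell\to\infty$ is $\infty$-trapped. Hence there are $\ell_0$ and $\eps_0>0$ such that all zeros of $F_\ell^{\kappa,\eps}$ lie in $\mathcal N$ whenever $\ell\geq\ell_0$ and $\kappa,\eps\leq\eps_0$. By Proposition \ref{Linearization}(a),(b), $F_\ell^{0,0}$ has no lateral zeros for any $\ell$. We first increase $\ell$ and then $(\kappa,\eps)$. This shows that $(F_\ell^{\kappa,\eps},\xi-\xi_*)$ has degree $\pm1$ for $\ell\geq\ell_0$ and $\kappa,\eps\leq\eps_0$.

At every zero of $F_\ell^{\kappa,\eps}$ on $\partial\Omega$, the numbers $\xi-\xi_*$ and $a_0^2-a^2$ are nonzero and have the same sign, by \eqref{Faces}. Therefore $(F_\ell^{\kappa,\eps},a_0^2-a^2)$ also has degree $\pm1$, and it has a zero in $\mathcal N$. Letting $\ell\to\infty$ with $\kappa$ and $\eps$ fixed completes the proof.
\end{proof}

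\section{Proof of the main theorem}\label{SecProof}

It remains to follow the trapped caps to the second singular orbit, which lies at $t=\pi/(4\eps)$, and to bound the geometry of the resulting submanifolds.

\begin{lemma}\label{Tail}
There are constants $t_0$ and $C$ such that the following holds for small $\eps\geq0$. Suppose that an $\infty$-trapped cap satisfies $t\geq t_0$, $|U|\leq t/10$ and $x\leq-2$ at some time after $s_0$. Then from that time on it is a graph $U(t)$ which extends to $t=\pi/(4\eps)$, and
\[
|U|\leq\frac t{10},\quad x\leq-1,\quad|U_t|\leq\min\left\{\frac1{10},\ C\cot(2\eps t)\right\},\quad|U_{tt}|\leq C .
\]
\end{lemma}

\begin{proof}
In the region $\{t\geq t_0,\ |U|\leq t/10\}$ we have $\eps|U|\leq\pi/40$. So the metric of the $U$-plane is within one percent of the Euclidean one, and its Christoffel symbols are bounded. By \eqref{f2}, $\langle V,\partial_t\rangle\geq1.9\,t-C_0$, while $|V_U|\leq t/10+C_0$. By Lemmas \ref{AngleLemma} and \ref{TrappedAngle}, $\alpha\leq\frac1{100}$ if $t_0$ is large and $\eps$ is small. Hence $t_s>0$ and $|U_t|<\frac1{10}$, and the cap stays in the region. Since $f\to\infty$, it reaches $t=\pi/(4\eps)$.

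In this region $|V|$ is comparable to the increasing function $\partial_tf_2$. Thus Lemma \ref{TrappedAngle} improves to
\[
\sin\alpha\leq C\left(|V|^{-1}+\eps\right)|V|^{-1}.
\]
So the curvature $|V|\sin\alpha$ of the cap is bounded, and therefore $U_{tt}$ is bounded. Also
\[
|U_t|\leq C\left(|V_U|/|V|+\alpha\right)\leq C/(\eps|V|)\leq C\cot(2\eps t).
\]
Finally,
\[
dx(V)=x\left(1-\eps^2-\frac{\kappa^2+\eps^2(\kappa^2x^2+y^2)}{K^2}\right)
\]
is negative for $x<0$. Hence $x_s\leq C\alpha$, and $\int\alpha\,ds\leq C/t_0+C\eps\log(1/\eps)$ is small. This gives $x\leq-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
\textit{Step 1.} Choice of the curve.

\vspace{2mm}

Consider a cap of the limit system with parameters in $\mathcal Z$. By Proposition \ref{LimitTrapped}, there is a level $t_*>t_0$ with the following properties.
\begin{enumerate}
\item The cap meets $\{t=t_*\}$ for the first time transversally, at a point with $|U|<t/10$ and $x<-R$.
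\item Between $\sigma=0$ and this point we have $x_s<0$ and $y,\rho>0$. On this arc $|Y|>r(\xi)$, except at $\sigma=0$, where $|Y|_\sigma>0$.
\item On this arc $K>\frac14$ once $K$ has reached $\frac12$.
\end{enumerate}
For (b), note that $y$ and $\rho$ increase as long as $K\leq\frac12$, by \eqref{SturmForm}. These conditions are open in all parameters. Since $\mathcal Z$ is compact, they hold, with one of finitely many levels $t_*$, on a compact neighborhood $\mathcal N$ of $\mathcal Z$ and for all small $\kappa$ and $\eps$.

Apply Proposition \ref{Existence} to $\mathcal N$. Let $k\geq8$ be a power of $2$ which is so large that $\kappa=1/k$ is admissible and that there is an integer $d\equiv3$ mod $8$ with $(d/k)^2\in[2+\eta,2+2\eta]$. The numbers $k$ and $d$ are fixed from now on, and constants may depend on them. For every large $n$ we obtain an $\infty$-trapped cap $X_n$ with $a=d/k$ and $\eps=(2n)^{-1/2}$. By (a), Lemma \ref{Tail} applies to it. By (c), it solves the unmodified equation \eqref{ODE}.

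\vspace{2mm}

\textit{Step 2.} The submanifold is an embedded copy of $W^{2n-1}(d)$.

\vspace{2mm}

The curve $X_n$ is simple. Indeed, $|Y|$ increases to $r(\xi)$ for $\sigma\leq0$ and is larger afterwards, $x$ decreases on the arc in (b), and $t$ increases beyond $t_*$ on the remaining part. Moreover, $\rho>0$ along $X_n$, and $y>0$ wherever $x=0$. Let $S_n\subset\C^3$ be the closure of the image of
\[
(s,e^{i\theta})\mapsto\left(xe^{i\theta},\ ye^{ik\theta},\ \rho e^{id\theta}\right).
\]
This map is injective. To see this, suppose that two points have the same image. If $x\neq0$, then their angles differ by $0$ or $\pi$, and $\pi$ is excluded because $d$ is odd and $\rho>0$. If $x=0$, then the angles agree because $y,\rho>0$ and $k$ and $d$ are coprime. In both cases the claim follows, since $X_n$ is simple.

Let $\Sigma_n=\Pi^{-1}(S_n)\cap S^{2n+3}$. It is the closure of $G\cdot X_n$, and $X_n$ consists of regular points. By Lemma \ref{Reduction}, $\Sigma_n$ is an embedded minimal submanifold away from the two orbits at the ends.

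At the first end, Lemma \ref{Caps}(a) shows that $x$ and $x_\sigma$ are comparable to $e^{\sigma/k}$ as $\sigma\to-\infty$. Hence $Y$ is a function of $x$ near $x=0$, with
\begin{equation}\label{NearOrigin}
\left|d^jY/dx^j\right|\leq Cx^{k/2-j},\qquad j=0,1,2,
\end{equation}
uniformly in $n$. So $S_n$ is a $C^2$ graph near the origin. Since $\Pi$ is a submersion at $p_0$, the set $\Sigma_n$ is a $C^2$ submanifold near $G\cdot p_0$.

For the second end, put $q=w\cdot w/|w|^2$, so that $|q|=2\eps\rho=\sin(2\eps t)$. The part $\{t>t_*\}$ of $\Sigma_n$ is the $d$-valued graph
\begin{equation}\label{Graph}
(z_1,z_2)=|w|\Psi(w),\qquad\Psi=\eps\left(x(t)e^{i\theta},\ y(t)e^{ik\theta}\right),\qquad e^{id\theta}=q/|q| .
\end{equation}
On this part $|w|\geq\frac12$, and
\[
|\nabla q|\leq C,\qquad\bigl|\nabla|q|\bigr|\leq C\cos(2\eps t),\qquad|\nabla^2q|\leq C\sqrt n,\qquad|q|\geq\eps t .
\]
By Lemma \ref{Tail}, the quantities $\eps|U|/|q|$, $U_\rho$ and $\cos^2(2\eps t)\,U_{\rho\rho}$ are bounded independently of $n$. The chain rule gives, for every branch and for $|q|<1$,
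\begin{equation}\label{GraphBounds}
|\Psi|+|\nabla\Psi|\leq C,\qquad|\nabla^2\Psi|\leq C\left(\frac1\eps+\frac1{|q|}+\sqrt n\right)\leq C\sqrt n .
\end{equation}
The set $\{|q|=1\}$ is a submanifold of codimension $n-1\geq2$. Hence the branches are $C^{1,1}$ across it, with the same bounds. Since $x\leq-1$, distinct branches differ by at least $2\eps\sin(\pi/d)$.

Thus $\Sigma_n$ is a closed embedded $C^{1,1}$ submanifold which is minimal almost everywhere. By elliptic regularity it is smooth and minimal. By section \ref{SubsecAction} it is diffeomorphic to $W^{2n-1}(d)$.

\vspace{2mm}

\textit{Step 3.} The cone over $\Sigma_n$ is area-minimizing for large $n$.

\vspace{2mm}

It suffices to prove this along a subsequence of any given sequence $n\to\infty$. So we may assume that $t_*$ is fixed and that the parameters of $X_n$ converge to those of a cap with $\eps=0$ which satisfies (a)-(c) for the same level. This cap is again $\infty$-trapped.

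We claim that there are $c,C>0$, independent of $n$, with the following property. For every $p\in\Sigma_n$ there is a $C^{1,1}$ map $\Lambda$ from the Euclidean ball $B(p,c/\sqrt n)$ to $\R^4$ which vanishes on the cone over $\Sigma_n$, such that
\begin{equation}\label{Defining}
d\Lambda_p\,d\Lambda_p^{\,T}\geq c\,I,\qquad|\nabla^2\Lambda|\leq C\sqrt n .
\end{equation}

If $t\geq2t_*$ at $p$, take $\Lambda=(z_1,z_2)-|w|\Psi$ for the branch of \eqref{Graph} through $p$. The branches are uniformly Lipschitz and separated by a fixed multiple of $\eps$. So for small $c$ no other part of the cone meets the ball, and \eqref{Defining} follows from \eqref{GraphBounds}.

Now let $t\leq2t_*$ at $p$. By continuous dependence and \eqref{NearOrigin}, the surfaces $S_n\cap\{t\leq3t_*\}$ converge in $C^2$ to a compact surface. This surface is embedded, by the argument of Step 2. Hence, in a ball of fixed radius around $\Pi(p)$, the surface $S_n$ is the zero set of a map $\Lambda_0$ to $\R^4$ with uniform $C^2$ bounds, whose differential at $\Pi(p)$ is an orthogonal projection. Take $\Lambda=\eps\,\Lambda_0\circ\Pi$. The map $\eps\Pi$ takes values in $\R^6$, has bounded differential, and its Hessian is $O(\sqrt n)$. At $p$ we have $z,q=O(\eps)$, so the gradients of its six components are orthonormal up to $O(\eps)$. This gives \eqref{Defining}.

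By \eqref{Defining}, a unit normal vector $v$ at $p$ is a linear combination of the vectors $\nabla\Lambda_j(p)$ with bounded coefficients. Hence $|A_v|\leq C\sqrt n$ for almost every $p$, and so for every $p$. Taylor's formula gives
\[
|\langle v,p'\rangle|=|\langle v,p'-p\rangle|\leq C\sqrt n\,|p-p'|^2
\]
for $p'\in\Sigma_n\cap B(p,c/\sqrt n)$, and this inequality is trivial for all other $p'\in\Sigma_n$. The cone has dimension $N=2n$, and $C\sqrt n\leq N/8$ for large $n$. So Lemma \ref{LawlorLemma} applies. Taking $n=2m+1$ proves the theorem.
\end{proof}

\begin{remark}[On the singularity]
The cones of Theorem \ref{MainTheorem} are homeomorphic to $\R^{4m+2}$. For $m\geq32$, however, the smooth structure of the regular part does not extend over the vertex. Otherwise the link would bound a smooth contractible manifold, and it would be a standard sphere by the $h$-cobordism theorem.
\end{remark}

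\begin{remark}[On the scope of the method]
The proof uses compactness arguments and gives no explicit value for $m_0$. In particular, we do not know whether the Kervaire sphere of dimension nine is the link of a minimizing cone. The reduction to an ODE relies on the cohomogeneity one action on $W^{2n-1}(d)$, and it does not cover Milnor's spheres or exotic spheres of even dimension.
\end{remark}

\end{document}
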